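\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title[Two Generators and Three Relations]{The Mapping Class Group of Large Genus Can Be Presented with Two Generators and Three Relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every sufficiently large $g$, the mapping class group of the closed oriented surface of genus $g$ has a presentation with two generators and three relations. Neither number can be lowered. We also prove that the mapping class group and the extended mapping class group have classifying spaces in which the number of cells of each dimension is bounded independently of the genus.
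\end{abstract}

\maketitle

\section{Introduction}

For a closed oriented surface $S_g$ of genus $g$, write $\Mod^{\pm}(S_g)$ for the group of isotopy classes of its homeomorphisms, and $\Mod(S_g)$ for the orientation-preserving subgroup. We ask how small a description of these groups can be.

The number of generators is well understood. Humphries \cite{Hu} showed that the least number of Dehn twists generating $\Mod(S_g)$, for $g\ge2$, is $2g+1$. Wajnryb \cite{Wa1} found a generating pair, and Korkmaz \cite{Ko} found one consisting of torsion elements. Du \cite{Du} obtained a torsion generating pair of $\Mod^{\pm}(S_g)$ for $g\ge5$. Lanier \cite{La} and Yildiz \cite{Yi} studied the possible orders of torsion generators.

Much less is known about the number of relations. Building on the work of Hatcher and Thurston \cite{HT} and of Harer \cite{Ha1}, Wajnryb gave an explicit presentation with $O(g^2)$ relations (see \cite{Wa2}). Other presentations are due to Matsumoto \cite{Ma} and Gervais \cite{Ge}. In all the published presentations that we know, the number of relations tends to infinity with $g$. In the other direction, $H_1(\Mod(S_g))=0$ and $H_2(\Mod(S_g))=\Z$ for $g\ge4$ \cite[Chapter 5]{FM}. So every finite presentation has more relations than generators, and in particular at least three relations. Our main result is that this bound is attained.

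\begin{theorem}\label{main}
For all sufficiently large $g$, the group $\Mod(S_g)$ has a presentation with $2$ generators and $3$ relations.
\end{theorem}

Thus $\Mod(S_g)$ is an efficient group, of deficiency exactly $-1$. We have not estimated how large $g$ must be. The following consequence applies in particular to the torsion generators of Korkmaz and of Du.

\begin{corollary}\label{cor}
For all sufficiently large $g$, the group $\Mod(S_g)$ can be presented on any generating pair with $5$ relations, and $\Mod^{\pm}(S_g)$ can be presented on any generating pair with $8$ relations.
\end{corollary}

Generators and relations are the cells of dimensions $1$ and $2$ in a classifying space. The independence of the genus persists in all dimensions.

\begin{theorem}\label{cells}
There are constants $C_0,C_1,C_2,\dots$ such that, for every $g$, both $\Mod(S_g)$ and $\Mod^{\pm}(S_g)$ have a $K(\pi,1)$-complex with at most $C_k$ cells in each dimension $k$.
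\end{theorem}

For example, $\dim H^k(\Mod(S_g);V)\le C_k\dim V$ for every genus and every finite-dimensional representation $V$ over any field.

The closest earlier results that we know concern finite groups. Guralnick, Kantor, Kassabov and Lubotzky \cite{GKKL1,GKKL2} found bounded presentations of the nonabelian finite simple groups other than ${}^2G_2(q)$. For alternating groups they use doubly transitive finite subgroups to make many relations conjugate to each other. In large genus, the Hurwitz bound excludes a finite group permuting $g$ handles doubly transitively, so we need a different method.

\section{Preliminaries}

\textbf{Notations:}

(a) In a product of mapping classes the rightmost factor acts first. We write $T_c$ for the right-handed Dehn twist about $c$, and $[a,b]=aba^{-1}b^{-1}$. Normal closures are denoted by $\ncl{\ }$.

(b) The surface $S_n^b$ has genus $n$ and $b$ boundary components, which mapping classes fix pointwise. Put $\Gamma_n=\Mod(S_n^1)$. We view $S_n^1$ as a disc with boundary $\partial$ and with $n$ holes in a row, each filled by a one-holed torus, called a \emph{handle}. The subgroup $\Gamma[i,j]\cong\Gamma_{j-i+1}$ is supported inside the round curve enclosing the handles $i,\dots,j$. The subgroup supported in the union of the handles is $\Gamma_1^n$.

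(c) Let $A,B$ be the standard twists generating $\Gamma_1$. Put $f=[B,A]=A^{-1}B$ and $\Phi_n=(f,\dots,f)\in\Gamma_1^n$.

\medskip
Moving the holes by translations turns braids into elements of $\Gamma_n$, which permute the factors of $\Gamma_1^n$. More generally, we can move discs containing several holes. We fix signs so that carrying a disc with boundary $c$ once positively around a disc with boundary $c'$ gives
\begin{equation}\label{push}
T_{c''}T_c^{-1}T_{c'}^{-1},
\end{equation}
where $c''$ encloses the two discs.

Let $\beta_1,\dots,\beta_{n-1}$ be the elementary braids and $\tau$ the twist about the boundary of the last handle. The \emph{rotation} $\rho_n=\beta_1\cdots\beta_{n-1}\tau$ satisfies $\rho_n^n=T_\partial$. Conjugation by $\rho_n$ permutes the factors of $\Gamma_1^n$ cyclically, and translates $\Gamma[i,j]$ to $\Gamma[i+1,j+1]$ when $j<n$.

Given $h$, the \emph{block} $\B_i$, for $i\ge0$, is the subsurface enclosing the handles $ih+1,\dots,(i+1)h$. For $\varphi\in\Gamma_h$ let $\varphi_i$ be its copy in $\B_i$. Let $\sigma_i$ be the positive braid exchanging $\B_i$ and $\B_{i+1}$ by translations. Conjugation by $\sigma_i$ exchanges $\varphi_i$ and $\varphi_{i+1}$. Hence the elements $\sigma_i\varphi_i$ satisfy the braid relations, as the $\sigma_i$ do.

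We use the following known facts; see \cite[Chapters 3--5]{FM}, \cite{Wa2} and \cite{Ha2,Ha3}.

\begin{lemma}\label{known}
\begin{enumerate}
\item For $n\ge3$, the group $\Gamma_n$ is perfect, is generated by the subgroups $\Gamma[i,i+1]$, and has a presentation with $O(n^2)$ relations.
\item For $g\ge2$, the capping map $\Gamma_g\to\Mod(S_g)$ is onto, and is injective on $\Gamma[i,g]$ for $i>1$. Its kernel is generated by $T_\partial$ and the conjugates of $T_aT_\varepsilon^{-1}$, where $a$ is nonseparating and $a,\varepsilon,\partial$ bound a pair of pants.
\item (Lantern relation.) If $c,c'$ are curves in a four-holed sphere with intersection number $2$, then $T_cT_{c'}T_\varepsilon$ is the product of the four boundary twists, for some curve $\varepsilon$ dividing the boundary components into pairs in the third possible way.
\item (Harer.) Mapping class groups of compact surfaces are of type $F_\infty$. For fixed $k$ and large $n$, the maps $\Gamma_n\to\Gamma_{n+1}$ and $\Gamma_n\to\Mod(S_n)$ induce isomorphisms on $H_k(\,\cdot\,;\Z)$.
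\end{enumerate}
\end{lemma}

\begin{lemma}[{see \cite[Lemma 2.1]{GKKL1}}]\label{change}
A group that has a finite presentation with $r$ relations can be presented on any generating set of size $d$ with $r+d$ relations.
\end{lemma}

Fix an interval in the boundary of $S_n^1$. A \emph{tethered subsurface of genus $h$} is an orientation-preserving embedding of $S_h^1$, together with an arc joining a base point of its boundary to that interval. Isotopy classes of these are the vertices of a complex $\mathcal{TS}_h(S_n^1)$, whose simplices are the sets that can be realized disjointly. The complex $\mathcal S_h(S_n)$ is defined in the same way, without tethers.

\begin{theorem}[{Putman \cite[Theorem D]{Pu}}]\label{putman}
For $n\ge h\ge1$, the complexes $\mathcal{TS}_h(S_n^1)$ and $\mathcal S_h(S_n)$ are $\frac{n-2h-1}{h+1}$-connected.
\end{theorem}

The vertices of a simplex of $\mathcal{TS}_h(S_n^1)$ are ordered along the interval, and $\Gamma_n$ preserves this order. By change of coordinates, $\Gamma_n$ is transitive on $j$-simplices, with stabilizers conjugate to $\Gamma[(j+1)h+1,n]$; compare \cite[\S1]{Pu}.

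\begin{lemma}\label{adjoin}
Let $n\ge3h+2$, let $\varphi\in\Gamma_h$, and put $x_i=\sigma_i\varphi_i$. Then $\Gamma_n$ is obtained from $\Gamma[h+1,n]$ by adjoining the generator $x_0$, subject to the relations that $x_0$ centralizes $\Gamma[2h+1,n]$ and that $x_0x_1x_0=x_1x_0x_1$.
\end{lemma}

\begin{proof}
Tether the blocks by parallel straight arcs, on the side of the row for which $\sigma_i$ takes the $i$th tether to the next one. Let $v_0$ be the resulting vertex on $\B_0$, and put $v_1=x_0v_0$, $v_2=x_1v_1$. These span a triangle with edges $e=(v_0,v_1)$, $x_1e=(v_0,v_2)$ and $x_0x_1e=(v_1,v_2)$.

The complex is simply connected, and the action has no inversions and one orbit each of vertices, edges and triangles. By Brown's presentation theorem \cite{Br}, $\Gamma_n$ is obtained from the stabilizer of $v_0$ by adjoining $x_0$, with the relations coming from the stabilizer of $e$ and one relation from the triangle. The former say that $x_0$ centralizes $\Gamma[2h+1,n]$. The two edge paths from $v_0$ to $v_2$ give the words $x_0x_1x_0$ and $x_1x_0$, so the latter is $x_0x_1x_0=x_1x_0\cdot x_1$.
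\end{proof}

\begin{lemma}\label{psi}
For large $h$ there is $\psi\in\Gamma_h$ with $\psi^h=T_\partial$ and $\Gamma_h=\langle\psi,\Phi_h\psi\Phi_h^{-1}\rangle$.
\end{lemma}

\begin{proof}
The elements $[w,\Phi_3]$, for $w\in\Gamma_3$, generate a normal subgroup of $\Gamma_3$. In the quotient the twists $A,B$ of the first handle commute, so they are equal by the braid relation. The same then holds for the twists about any two curves meeting once. Hence the quotient is cyclic, and so trivial. Choose $w_1,\dots,w_r$ such that the elements $e_i=[w_i,\Phi_3]$ generate $\Gamma_3$.

Put $a=2^r$ and assume $h\ge24a$. For $\gamma\in\Gamma_3$ let $\gamma^{(l)}$ be its copy at \emph{position} $l$, that is, in $\Gamma[3l+1,3l+3]$. Put $w=\prod_iw_i^{(2^i)}$, $e=\prod_ie_i^{(2^i)}$ and $\psi=w^{-1}\rho_hw$. Then $w\Phi_hw^{-1}=e\Phi_h$, and $\Phi_h$ commutes with $\rho_h$. So it suffices to show that $H=\langle\rho_h,e\rho_he^{-1}\rangle$ is $\Gamma_h$.

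The group $H$ contains
$$z_l=[e,\rho_h^{3l}]=\prod_ie_i^{(2^i)}\prod_i(e_i^{-1})^{(2^i+l)}\qquad(l=3a,\ 6a).$$
For $i\ne j$, use $\rho_h$ to translate $z_{3a}$ by $a-2^i$ positions and $z_{6a}$ by $a-2^j$ positions. The translates have only the position $a$ in common, so their commutator is $[e_i,e_j]^{(a)}$. These translates also show that $H\cap\Gamma_3^{(a)}$ is normalized by every $e_i^{(a)}$. As $\Gamma_3$ is perfect, $\Gamma_3^{(a)}\le H$. Now conjugate by powers of $\rho_h$ and apply Lemma \ref{known}(1).
\end{proof}

\section{The main result and the proof}

Put $G=\Mod(S_g)$, with $g$ large. For a surjection $P\to G$ with kernel $K$, write $\Lambda(P)=K/[K,P]$. Since $G$ is perfect, there is a natural exact sequence
\begin{equation}\label{five}
H_2(P)\to H_2(G)\to\Lambda(P)\to H_1(P)\to0.
\end{equation}
In particular $\Lambda(\Gamma_g)=0$, by Lemma \ref{known}. We call the elements of $K$ \emph{relators}. Dividing $P$ by the normal closure of some relators divides $\Lambda(P)$ by their classes.

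For letters $x,t$ put $x_i=t^ixt^{-i}$. For $j\ge2$ define
$$E_j=\langle x,t\mid x_0x_1x_0=x_1x_0x_1,\ \ [x_0,x_i]=1\ \ (2\le i\le j)\rangle,$$
and let $E=E_2$. In any quotient of $E$ we write, for $j\ge1$,
$$u_j=(x_0\cdots x_{j-1})^{-1}t,\qquad L_j=x_{j-1}\cdots x_1x_0^2x_1\cdots x_{j-1},\qquad D_j=\langle x_j,u_j,L_j\rangle.$$
We denote by $Z_i$ the image of the centralizer of $x_i$ \emph{in $E$}.

\begin{proof}[Proof of Theorem \ref{main}]
The proof has five steps.

Step 1. For $j\ge2$, $w\in D_{j-1}$ and $z\in Z_j$, the group $E_j/\ncl{wz}$ is obtained from $E$ by adding one relation.

Step 2. We choose a large integer $k$ and a homomorphism $E_k\to G$, and determine the images of $D_2$, $D_{k-1}$ and $D_k$.

Step 3. The map $E\to G$ is a composition of surjections $E\to P_0\to G$, where $P_0$ has a presentation with three generators and three relations and $\Lambda(P_0)$ is cyclic.

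Step 4. The group $G$ is obtained from $E_k$ by imposing a short list of relators in $D_{k-1}$ and one further relator $J$.

Step 5. Over $P_0$, all these relators can be replaced by a single one, of the form treated in Step 1.

\medskip
\noindent\textbf{The proof of Step 1:}

In $E_j$, any $j+1$ consecutive elements $x_i$ satisfy the relations of the braid group. We first check three facts in $E_j$, which then hold in all its quotients.
\begin{itemize}
\item[(E1)] $D_j\le D_{j-1}$, and $D_j$ centralizes $x_0,\dots,x_{j-2}$.
\item[(E2)] $D_j\le Z_i$ for $0\le i\le j-2$.
\item[(E3)] $x_0,\dots,x_{j-2}\in Z_j$.
\end{itemize}
The inclusion in (E1) follows from
$$x_j=u_{j-1}x_{j-1}u_{j-1}^{-1},\qquad u_j=x_{j-1}^{-1}u_{j-1},\qquad L_j=x_{j-1}L_{j-1}x_{j-1}.$$
For $0\le i\le j-2$, both $t$ and $x_0\cdots x_{j-1}$ conjugate $x_i$ to $x_{i+1}$, so $u_j$ commutes with $x_i$. So do $x_j$ and $L_j$, by the braid relations.

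By (E1), $D_j\le D_2\le Z_0$. Already in $E$, the element $x_ix_{i+1}$ conjugates $x_i$ to $x_{i+1}$. Hence it conjugates $Z_i$ to $Z_{i+1}$, and (E2) follows from (E1). Finally, $x_{-2}$ and $u_2$ lie in $Z_0$, and $u_2^{-1}x_{-i}u_2=x_{-i-1}$ for $2\le i<j$. So $x_{-j},\dots,x_{-2}\in Z_0$, and conjugating by $t^j$ gives (E3).

We prove the assertion of Step 1 by induction on $j$. It is trivial for $j=2$. Let $w\in D_j$ and $z\in Z_{j+1}$ be given in $E_{j+1}$. By (E3),
$$u_j^{-1}zu_{j-1}=t^{-1}(x_0\cdots x_{j-1})\,z\,(x_0\cdots x_{j-2})^{-1}t\in Z_j.$$
Lift this element to $z'\in Z_j\le E_j$. Lift $w$ to $\tilde w\in D_j\le E_j$, and put $w'=u_{j-1}^{-1}\tilde wu_j\in D_{j-1}$.

In $E_j/\ncl{w'z'}$ the element $w'$ commutes with $x_j$. Therefore
$$(x_0\cdots x_{j-2})^{-1}x_{j+1}(x_0\cdots x_{j-2})=u_{j-1}x_ju_{j-1}^{-1}=(\tilde wu_j)x_j(\tilde wu_j)^{-1}.$$
The right side lies in $D_j$, so it commutes with $x_{j-2}$. It follows that $x_{j+1}$ commutes with
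$$(x_0\cdots x_{j-2})x_{j-2}(x_0\cdots x_{j-2})^{-1}=(x_1\cdots x_{j-2})^{-1}x_0(x_1\cdots x_{j-2}).$$
It already commutes with $x_1,\dots,x_{j-2}$, so $[x_0,x_{j+1}]=1$. In $E_{j+1}$ we have $w'z'=u_{j-1}^{-1}wzu_{j-1}$. Hence $E_j/\ncl{w'z'}=E_{j+1}/\ncl{wz}$, which completes the induction.

\medskip
\noindent\textbf{The proof of Step 2:}

Choose distinct odd primes $\ell,\ell'=O(\log g)$ not dividing $g$. There is a reduced residue class modulo $4\ell\ell'$ whose members $h$ satisfy $\ell\ell'\mid g-2h$ and $8\nmid g-2h$. By the Siegel--Walfisz theorem on primes in progressions, this class contains more than ten primes in $[g^{1/10},2g^{1/10}]$. Let $h$ be one of them not dividing $g$. Then
$$g-2h=\mu m,\qquad \mu\in\{1,2,4\},\qquad m=pq,$$
where $p,q\ge3$ are odd and coprime, and $h\nmid m$. Put $g_j=g-jh$. Let $k$ be the largest integer with $k\equiv2\pmod h$ and $g_k\ge4h$. Then
\begin{equation}\label{size}
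g_{k-1}=O(h^2),\qquad k\ge h^8.
\end{equation}

We use blocks of genus $h$ in $S_g^1$. Let $Y_j=\Gamma[jh+1,g]\cong\Gamma_{g_j}$, and let $R_j$ be its rotation. For $j\ge1$ we also regard $Y_j$ as a subgroup of $G$. Let $c_j$ be the curve enclosing $\B_0,\dots,\B_{j-1}$, and $c_j'$ the curve enclosing the remaining handles. These two curves are isotopic in $S_g$.

Take $\psi$ from Lemma \ref{psi} and put $\varphi=\psi^{m+h}$. Let $f_*$ be the copy of $f$ in the last handle. Define
$$x=\sigma_0\varphi_0,\qquad t=R_0^hf_*.$$
Then $x_i=\sigma_i\varphi_i$ for $0\le i\le k$, so we obtain a homomorphism $E_k\to G$.

The element $R_j^h$ applies to the last $h$ handles a twisting that does not depend on $j$, and then carries them together to the position of $\B_j$. Thus $R_j^h=\sigma_jR_{j+1}^h$. Put $\omega_j=\varphi_0\cdots\varphi_{j-1}$. Moving the factors $\varphi_i$ to the right gives
$$x_0\cdots x_{j-1}=\sigma_0\cdots\sigma_{j-1}\omega_j,\qquad x_{j-1}\cdots x_0=\sigma_{j-1}\cdots\sigma_0\varphi_0^j.$$
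Using \eqref{push} and $T_{\partial\B_j}=\psi_j^h$, we get for $1\le j\le k$
\begin{equation}\label{uL}
u_j=\omega_j^{-1}R_j^hf_*,\qquad L_j=\omega_j\,T_{c_{j+1}}T_{c_j}^{-1}\,\psi_j^{\,j(m+h)-h}.
\end{equation}
In particular, $u_j\in\omega_j^{-1}Y_j$ and $L_j\in\omega_jY_j$ in $G$.

\medskip
\noindent\emph{Claim. Let $j\in\{2,k-1,k\}$. Let $v=\gamma R_j^bF\in G$, where $\gamma\in\Gamma[1,jh]$ commutes with $\omega_j$ and $F\in\Gamma_1^{g_j}\le Y_j$. Suppose that $\nu=\gcd(b,g_j)$ is less than $h$, and that $(R_j^bF)^{g_j/\nu}\in\Phi_{g_j}\langle T_{c_j}\rangle$. Then the subgroup generated by the elements $v^iL_jv^{-i}$, for $0\le i<2g_j$, contains $Y_j$.}

\medskip
By \eqref{uL}, $L_j=\psi_j^s\zeta$, where $s\equiv jm\not\equiv0\pmod h$ and $\zeta$ centralizes both $\Mod(\B_j)$ and $\Gamma_1^{g_j}$. The conjugate of $L_j$ by $v^{g_j/\nu}$ is $(\Phi_h\psi^s\Phi_h^{-1})_j\,\zeta$. Modulo the central element $\psi^h$, the elements $\psi^s$ and $\psi$ generate the same group. So, by Lemma \ref{psi} and the perfectness of $\Gamma_h$, the group generated by $L_j$ and this conjugate has commutator subgroup $\Mod(\B_j)$.

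The subgroup in the Claim therefore contains
$$v^i\Mod(\B_j)v^{-i}=R_j^{bi}\Mod(\B_j)R_j^{-bi}\qquad(0\le i<g_j/\nu).$$
Here $bi$ runs through all multiples of $\nu$ modulo $g_j$. As $\nu<h$, every $\Gamma[l,l+1]$ with $jh<l<g$ lies in one of these groups. This proves the Claim.

Since $\gcd(h,g_j)=1$, the Claim applies to $v=u_j$. Thus for $j\in\{2,k-1,k\}$ the image of $D_j$ in $G$ is $Y_j\times\langle\omega_j\rangle$.

\medskip
\noindent\textbf{The proof of Step 3:}

The two defining relators of $E$ are conjugate to $[x,u_2]^{\pm1}$ and $[x,x_2]$. We shall deduce both from relations that also contribute to killing $\Lambda$, using the fact that an element commutes with its roots.

In $G$, put $\Theta=\psi_0\psi_1$ and $M=\langle x,\Theta,Y_2\rangle$. The elements $x$ and $\Theta$ are central in $M$, and $L_2,u_2,x_2\in M$. By \eqref{push},
$$x^2=T_{c_2}\Theta^m=(R_2^\mu\Theta)^m.$$
So $\kappa=x(R_2^\mu\Theta)^{-(m-1)/2}$ satisfies $\kappa^m=x$. Write $\kappa=\gamma\eta$, with $\gamma\in\langle x,\Theta\rangle$ and $\eta=R_2^{-\mu(m-1)/2}$. For $w\in\Gamma_1^{g_2}\le Y_2$ put
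$$\kappa_1=\kappa^q,\qquad\kappa_2=w\kappa^pw^{-1},\qquad v=\kappa_1\kappa_2.$$
Then $\kappa_1^p=\kappa_2^q=x$ and $v=\gamma^{p+q}\eta^{p+q}F$, where $F=\eta^{-p}w\eta^pw^{-1}\in\Gamma_1^{g_2}$.

As $(p+q)(m-1)/2$ is prime to $m$, the element $\eta^{p+q}$ permutes the last $g_2$ handles in $\mu$ cycles of length $m$. Index each cycle by $\Z/m$ so that $\eta^{p+q}$ adds $1$. Then $\eta^p$ adds $s$, where $s\equiv0\pmod p$ and $s\equiv1\pmod q$. So we may take $2\le s\le m-2$. On each cycle choose the coordinates of $w$ to be $w_0=A$, $w_1=B$, and $w_i=1$ otherwise. Since $F_i=w_{i+s}w_i^{-1}$, we have
$$F_{m-1}\cdots F_1F_0=BAB^{-1}A^{-1}=f.$$
Thus $(\eta^{p+q}F)^m$ is a power of $T_{c_2}$ times an element of $\Gamma_1^{g_2}$ whose coordinates are all conjugate to $f$. After conjugating $\kappa_1$ and $\kappa_2$ by a common element of $\Gamma_1^{g_2}$, these coordinates equal $f$. Now the Claim applies to $v$.

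Both $\langle x,L_2,v\rangle$ and $\langle x,L_2,u_2\rangle$ therefore contain $Y_2$. Hence they contain $\Theta^m$ and $\omega_2=\Theta^{m+h}$, and so both equal $M$. Choose words $U,V$ such that, in $G$,
$$u_2=\kappa_1\,U(x,L_2,v),\qquad x_2=v\,V(x,L_2,u_2).$$

Now consider the free group on the letters $x,y,\kappa_1,\kappa_2$, and in it the words
$$L=yx^2y,\qquad v=\kappa_1\kappa_2,\qquad u=\kappa_1U(x,L,v),\qquad t=xyu.$$
Define
\begin{align*}
P_1&=\langle x,y,\kappa_1,\kappa_2\mid xyx=yxy,\ \ \kappa_1^p=x,\ \ \kappa_2^q=x\rangle,\\
P_0&=P_1/\ncl{\,(tyt^{-1})^{-1}\,v\,V(x,L,u)\,}.
\end{align*}
Both groups map to $G$, with $y\mapsto x_1$. In $P_1$ the element $x$ commutes with $L,\kappa_1,\kappa_2$, and hence with $v$ and $u$. So $txt^{-1}=y$. In $P_0$ it also commutes with $tyt^{-1}$. Moreover, the subgroup $\langle x,t\rangle$ of $P_0$ contains successively $y,L,u,v,\kappa_1,\kappa_2$. Thus $P_0$ is a quotient of $E$. It maps onto $G$, since $x_0,x_1$ and $Y_2$ generate $G$ by Lemma \ref{adjoin}.

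The words $x,y,t,v$ form a basis of the free group, and the last relation of $P_0$ expresses $v$ in terms of $x,y,t$. So $P_0$ has a presentation on $x,y,t$ with three relations.

It remains to control $\Lambda(P_0)$. As $p$ and $q$ are coprime, $H_1(P_1)=\Z$. By \eqref{five}, $\Lambda(P_1)\cong\Z\oplus C$, where $C$ is the image of the cyclic group $H_2(G)$. The map $H_2(M)\to H_2(G)$ is onto, because $Y_2\le M$. By Hopf's formula, every element of $C$ is therefore the class of a word in $x,L,u$ that is trivial in $G$. Multiply $V$ by such a word, so that the $C$-coordinate of the last relator of $P_0$ generates $C$. Then $\Lambda(P_0)$ is cyclic.

\medskip
\noindent\textbf{The proof of Step 4:}

The image of $D_{k-1}$ in $G$ is isomorphic to $\Gamma_{g_{k-1}}\times\Z$. By \eqref{size} and Lemmas \ref{known} and \ref{change}, it has a presentation on $x_{k-1},u_{k-1},L_{k-1}$ with relators $r_1,\dots,r_{N-2}$, where $N=O(h^4)$. Put
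$$Q=E_k/\ncl{r_1,\dots,r_{N-2}}.$$
We show that the capping map factors through a surjection $\theta\colon\Gamma_g\to Q$.

The subgroup $D_{k-1}$ of $Q$ injects into $G$. Inverting this injection defines $\theta$ on $Y_{k-1}$. We have $\theta(x_{k-1})=x_{k-1}$, and $\theta(Y_k)\le D_k$ by Step 2. For $j=k-2,\dots,0$ in turn, extend $\theta$ from $Y_{j+1}$ to $Y_j$ by $\theta(x_j)=x_j$. By Lemma \ref{adjoin}, this is possible provided that $x_j$ centralizes $\theta(Y_{j+2})$. For $j=k-2$ that group lies in $D_k$. For smaller $j$ it lies in $\langle x_{j+2},\dots,x_{k-2},D_{k-1}\rangle$. So the condition holds by (E1).

The resulting map $\theta$ on $Y_0=\Gamma_g$ lifts the capping map. Its image contains $x_0,\dots,x_{k-2}$. By \eqref{uL} it also contains $u_{k-1}L_{k-1}$, and hence $t$. So $\theta$ is onto.

Next we construct a relator that kills the kernel of the capping map. Let $a$ be a nonseparating curve in the first handle after $\B_k$. Join one side of $a$ to the left end of that handle by an arc. We can then treat $a$ as one more hole in the row $\B_0,\dots,\B_k$. Let $\varsigma$ be the elementary braid on the last two holes of this row. The pure braid $\varsigma^2$ defines an element $\hat\pi_k\in Y_k$.

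In $\Gamma_g$, put $\hat\pi_i=x_i^{-1}\hat\pi_{i+1}x_i$ for $i=k-1,\dots,0$. Pure braids on this row commute with all the $\varphi_i$, so $\hat\pi_i=\sigma_i^{-1}\hat\pi_{i+1}\sigma_i$. The braid relations and \eqref{push} give
$$\hat\pi_0\cdots\hat\pi_{k-1}=\varsigma\,\sigma_{k-1}\cdots\sigma_1\sigma_0^2\sigma_1\cdots\sigma_{k-1}\,\varsigma^{-1}=T_\alpha T_{c_k}^{-1}T_a^{-1}.$$
Here $\alpha$ is the band sum of $c_k$ and $a$ along an arc that passes beside $\B_k$ and crosses $c_k'$ once. A neighbourhood of the union of this arc, the curve $a$, and the pair of pants bounded by $c_k,c_k',\partial$ is a four-holed sphere. Its boundary consists of $a,c_k,\partial$ and a curve $\alpha'$ lying inside $c_k'$. Put $\hat\pi=T_{\alpha'}T_{c_k'}^{-1}T_a^{-1}\in Y_k$. By the lantern relation,
$$\hat J:=\hat\pi_0\cdots\hat\pi_{k-1}\hat\pi^{-1}=T_\alpha T_{c_k'}T_{c_k}^{-1}T_{\alpha'}^{-1}=T_\partial T_aT_\varepsilon^{-1},$$
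where $a,\varepsilon,\partial$ bound a pair of pants. By Lemma \ref{known}(2), $\Gamma_g/\ncl{\hat J}$ is a central extension of $G$. Since $\Lambda(\Gamma_g)=0$, it equals $G$.

Choose $\pi_k,\pi\in D_k\le E_k$ with the same images in $G$ as $\hat\pi_k,\hat\pi$. In $E_k$ put
$$\pi_i=x_i^{-1}\pi_{i+1}x_i,\qquad J=\pi_0\cdots\pi_{k-1}\pi^{-1}.$$
Then $J=\theta(\hat J)$ in $Q$, and therefore
\begin{equation}\label{all}
G=E_k/\ncl{r_1,\dots,r_{N-2},J}.
\end{equation}

We record some properties of these elements in $E_k$. For $i\ge1$ we have $\pi_i\in D_i$, so
\begin{equation}\label{J}
J\in\pi_0\pi_1Z_0.
\end{equation}
For $0\le i\le k-1$, the element $x_i$ commutes with $\pi_l$ whenever $l\ne i,i+1$. If $l\ge i+2$, this is (E1). If $l=i-1$, it holds because $x_ix_{i-1}$ conjugates the pair $(x_i,\pi_{i-1})$ to $(x_{i-1},\pi_{i+1})$. The case $l<i-1$ then follows from the definition of $\pi_l$. Consequently, for $0\le i\le k-2$,
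\begin{equation}\label{slide}
x_ix_{i+1}\ \text{ conjugates }\ (x_i,\ \pi_i\pi_{i+1},\ Z_i)\ \text{ to }\ (x_{i+1},\ \pi_{i+1}\pi_{i+2},\ Z_{i+1}).
\end{equation}
So in any quotient of $E_k$ in which $[x_0,\pi_0\pi_1]=1$, the element $J$ commutes with $x_0,\dots,x_{k-2}$. By \eqref{J}, $G$ is such a quotient.

\medskip
\noindent\textbf{The proof of Step 5:}

Put $d=2g_{k-1}$. By \eqref{size}, $Nd=O(h^6)$, so $Nd\le k-3$. Let
$$W=\langle x_0,\dots,x_{k-3+d}\rangle.$$
By induction, $u_{k-1}^iL_{k-1}u_{k-1}^{-i}\in\langle x_0,\dots,x_{k-2+i}\rangle$ for $i\ge0$. In $G$ we have $u_{k-1}L_{k-1}\in Y_{k-1}$, so by the Claim $u_{k-1}$ is a word in these conjugates with $0\le i<d$. This gives a relator $r_0\in D_{k-1}\le E_k$ such that $t\in Wr_0$. Put $r_N=J$.

Let $P'$ be the quotient of $P_0$ by the relations of $E_k$ and the relation $[x_0,\pi_0\pi_1]=1$. By Step 3, $\Lambda(P')$ is cyclic. It is generated by the classes of $r_1,\dots,r_{N-2}$, because $\Lambda(Q)$ is a quotient of $\Lambda(\Gamma_g)=0$. So we can choose a product $r_{N-1}\in D_{k-1}$ of powers of these relators such that the class of
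$$\Pi=\prod_{i=0}^Nt^{id}r_it^{-id}$$
generates $\Lambda(P')$. Let $P=P'/\ncl{\Pi}$, and let $K$ be the kernel of $P\to G$. Then $K=[K,P]$. In particular $P$ is perfect, so by Gr\"un's lemma the quotient $\bar P$ of $P$ by its centre has trivial centre.

Every $r_i$ commutes with $x_0,\dots,x_{k-3}$ in $P$. Suppose that $r_0=\dots=r_{j-1}=1$ in some quotient of $P$. There the relation $\Pi=1$ reads
$$r_j^{-1}=\prod_{i>j}t^{(i-j)d}r_it^{-(i-j)d}.$$
Each factor on the right commutes with $x_l$ for $Nd\le l\le k-3+d$. Hence $r_j$ centralizes $W$ in that quotient.

For $j=0$ this applies to $P$ itself. Since $P=\langle W,r_0\rangle$, the element $r_0$ is central. So $r_0=1$ in $\bar P$, and $W$ maps onto $\bar P$. For $j=1,\dots,N$ in turn, it follows that $r_j$ is central in $\bar P$, and hence trivial there. By \eqref{all}, $K$ is central in $P$. Thus $K=[K,P]=1$, and $P=G$.

Finally we count the relations. By (E2), $t^{-ld}r_it^{ld}\in Z_0$ in $E_k$ for $i<N$ and $0\le l\le N$. Together with \eqref{J}, this shows that $\Pi$ is conjugate in $E_k$ to an element of $\pi_0\pi_1Z_0$. In particular, the relation $[x_0,\pi_0\pi_1]=1$ follows from $\Pi=1$ and can be dropped.

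By \eqref{slide}, $\Pi$ is conjugate to an element of $\pi_{k-1}\pi_kZ_{k-1}\subset D_{k-1}Z_{k-1}$. Conjugating once more, by $x_{k-1}x_k\in D_{k-1}$, puts it in $D_{k-1}Z_k$. By Step 1 there is a word $r(x,t)$ with $E_k/\ncl{\Pi}=E/\ncl{r}$. Hence $G=P_0/\ncl{r}$.

The group $P_0$ has a presentation on $x,y,t$ with three relations, and these imply $y=txt^{-1}$. So the fourth relation $r=1$ may be replaced by
$$y=txt^{-1}\,r(x,t).$$
Use this relation to eliminate $y$. Two generators and three relations remain.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
To present $\Mod^\pm(S_g)$, add a reflection, the relation that its square is trivial, and two relations describing its action on $x$ and $t$. This gives six relations. Now apply Lemma \ref{change} to both groups.
\end{proof}

\begin{remark}
Saving relations by forcing relators to be central is a known device for finite groups; see \cite{CHRR,GKKL2}. The overlapping translates in Lemma \ref{psi} go back to \cite{NN}, and related arguments for Dehn twists appear in \cite{BK,Yi}. The root $\kappa$ is modelled on the roots of Dehn twists found by Margalit and Schleimer \cite{MS}.
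\end{remark}

\section{Cells of higher dimension}

In this section the letters $h,k,m,n$ are free again. Call a family of modules over group rings \emph{$k$-bounded} if its members have free resolutions whose ranks in degrees at most $k$ have a common bound. A family of groups is $k$-bounded if the trivial modules $\Z$ are. Induction from subgroups preserves this property of modules. Taking mapping cones repeatedly gives the following standard fact.

\begin{lemma}\label{cone}
Given a family of exact sequences $M_k\to\dots\to M_0\to M\to0$, if $M_j$ is $(k-j)$-bounded for every $j$, then $M$ is $k$-bounded.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{cells}]
There are three steps.

Step 1. The groups $\Gamma_n$ are $k$-bounded for every $k$.

Step 2. So are the groups $\Mod(S_g)$ and $\Mod^\pm(S_g)$.

Step 3. These bounds give the required complexes.

\medskip
\noindent\textbf{The proof of Step 1:}

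The case $k=1$ holds because $\rho_n$ and $\Gamma[1,2]$ generate $\Gamma_n$ for $n\ge2$. Let $k\ge2$. By induction, choose free resolutions $F^n$ of $\Z$ over $\Gamma_n$, with $F^n_0=\Z\Gamma_n$ and with bounded ranks in degrees less than $k$. The module $\Omega_n=\ker(F^n_{k-1}\to F^n_{k-2})$ is finitely generated by Lemma \ref{known}(4). We must bound its minimal number of generators $d_n$.

Call a submodule \emph{small} if it has $O(1)$ generators, with a constant independent of $n$. For $\Gamma_m\le\Gamma_n$, any two equivariant chain maps $F^m\to F^n$ over $\Z$ differ by $\partial s+s\partial$ for some homotopy $s$. So they agree on $\Omega_m$ modulo the small submodule of $\Omega_n$ generated by $\partial s(F^m_{k-1})$.

Let $n$ be large and put $h=\lfloor n/(k+2)\rfloor$. By Theorem \ref{putman}, $\mathcal{TS}_h(S_n^1)$ is $(k-1)$-connected. Its chain groups are $\Z[\Gamma_n/\Gamma_{n-(j+1)h}]$. By Lemma \ref{cone}, the kernel of $\Z[\Gamma_n/\Gamma_{n-h}]\to\Z$ is $(k-1)$-bounded. A mapping cone now gives a free resolution $F'$ of $\Z$ which is obtained from $\Z\Gamma_n\otimes_{\Gamma_{n-h}}F^{n-h}$ by adding $O(1)$ basis elements in each degree up to $k$. A composition of chain maps $F^n\to F'\to F^n$ over $\Z$ is homotopic to the identity. Hence $\Omega_n$ is generated by the image of $\Omega_{n-h}$ and a small submodule. After a bounded number of repetitions, $\Omega_n$ is generated by a small submodule and the image of $\Omega_m$, for some $m\le n/2$.

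This subgroup $\Gamma_m$ is the first factor of a product $\Gamma_m\times\Gamma_m\to\Gamma_n$, whose factors are exchanged by a braid $\sigma$. Choose an equivariant chain map $\chi\colon F^m\otimes F^m\to F^n$ over $\Z$. For $z\in\Omega_m$ put $\alpha(z)=\chi(z\otimes1)$ and $\beta(z)=\chi(1\otimes z)$. Modulo a small submodule, $\beta=\sigma\alpha$.

For $\gamma\in\Gamma_m$ write $\gamma-1=\partial c$ with $c\in F_1^m$. Then $z\otimes(\gamma-1)=\pm\partial(z\otimes c)$. The modules $F^m_{k-1}\otimes F^m_1$ and $F^m_1\otimes F^m_{k-1}$ have bounded rank. So, modulo a small submodule, the second factor fixes every $\alpha(z)$ and the first factor fixes every $\beta(z)$.

Let $z_1,\dots,z_{2r}$ generate $\Omega_m$, where $r=\lceil d_m/2\rceil$. Modulo the small submodules above, the submodule generated by the $r$ elements $\alpha(z_i)+\beta(z_{r+i})$ contains all $\alpha((\gamma-1)z_i)$ and all $\beta((\gamma-1)z_{r+i})$. Hence it contains $\alpha(I\Omega_m)$, where $I$ is the augmentation ideal of $\Gamma_m$. The exact sequence
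$$0\to H_k(\Gamma_m)\to\Omega_m/I\Omega_m\to F^m_{k-1}/IF^m_{k-1}$$
and Lemma \ref{known}(4) show that $\Omega_m/I\Omega_m$ has $O(1)$ generators. Therefore $d_n\le d_m/2+O(1)$ with $m<n$, and the sequence $d_n$ is bounded.

\medskip
\noindent\textbf{The proof of Step 2:}

For $b\ge2$, the group $\Mod(S_g^b)$ acts on the ordered complex of arcs joining two of its boundary components. This complex is $(g-2)$-connected. The action preserves the order of the vertices of each simplex and is transitive on $j$-simplices, with stabilizer $\Mod(S_{g-j}^{b+j-1})$; see \cite[\S2]{Wah}. Apply Lemma \ref{cone} to its chain complex, and use induction on $k$ and then on $b$, starting from Step 1. We find that for each fixed $b\ge1$ the family $\Mod(S_g^b)$ is $k$-bounded for all $k$. Finitely many small genera cause no difficulty, by Lemma \ref{known}(4).

The group $\Mod(S_g)$ acts transitively on the ordered $j$-simplices of $\mathcal S_1(S_g)$, with stabilizer $\Mod(S_{g-j-1}^{j+1})$ when $g$ is large compared with $j$. Compute the homology of this complex with ordered chains, allowing repeated vertices. The number of orbits of basis elements in each degree is bounded. So Theorem \ref{putman} and Lemma \ref{cone} show that the groups $\Mod(S_g)$ are $k$-bounded. For $\Mod^\pm(S_g)$, apply Lemma \ref{cone} to the periodic resolution of $\Z$ by copies of $\Z[\Mod^\pm(S_g)/\Mod(S_g)]$.

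\medskip
\noindent\textbf{The proof of Step 3:}

By Corollary \ref{cor}, and finite presentability in the remaining genera, the groups have presentation complexes of bounded size. Suppose that for some $k\ge2$ we have built $k$-complexes of bounded size with the right fundamental groups and with $(k-1)$-connected universal covers. Their groups $\pi_k$ are the modules of cellular $k$-cycles of these covers. By Step 2 and Schanuel's lemma, these modules have a bounded number of generators. Attach a $(k+1)$-cell along each generator and continue. The union is the required $K(\pi,1)$-complex.
\end{proof}

\end{document}
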